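# The computational threshold of the ferromagnetic Potts model on bounded-degree graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galanis, Štefankovič, Vigoda and Yang proved that approximating the ferromagnetic Potts partition function on graphs of maximum degree $\Delta$ is #BIS-hard beyond the order–disorder threshold of the random $\Delta$-regular graph. We prove the matching algorithmic result. For every real $q>2$, every $\Delta\ge3$ and every edge weight below that threshold, random-cluster Glauber dynamics started from the empty configuration converges in polynomial time on every graph of maximum degree $\Delta$. This gives an FPRAS.

## 1. Introduction

Let $G=(V,E)$ be a simple graph with $n$ vertices and $m\ge1$ edges. The random-cluster measure with parameters $q,w>0$ is
$$\mu_{G,w}(A)=\frac{w^{|A|}q^{k(A)}}{Z_G(q,w)},\qquad A\subseteq E,$$
where $k(A)$ is the number of components of $(V,A)$. Edges in $A$ are *open*, and $u\leftrightarrow v$ means that an open path joins $u$ and $v$. For integer $q$, $Z_G(q,w)$ is the $q$-state Potts partition function at inverse temperature $\beta=\log(1+w)$, and colouring the components independently and uniformly gives a Potts sample.

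The order–disorder threshold is
$$w_o(q,\Delta)=\frac{q-2}{(q-1)^{1-2/\Delta}-1}-1,\qquad \beta_o=\log(1+w_o).$$

### Previous results

For integers $q,\Delta\ge3$ and $w>w_o$, approximating $Z_G$ on graphs of maximum degree $\Delta$ is #BIS-hard [12]. On the other side of the threshold, the best algorithms valid for all such graphs are the following.

* Carlson, Davies, Fraiman, Kolla, Potukuchi and Yap [5] give an FPTAS for $\beta\le(1-\xi)\beta_o$, when $q$ and $\Delta$ are large in terms of $\xi>0$. This improves [3, 4, 7].
* Miao [18] gives a near-linear-time sampler for $w\le0.1\,w_o$, for all integers $q,\Delta\ge3$.

The full range $w<w_o$ has been reached on *random* regular graphs [14, 10, 11]. Galanis and Štefankovič [11], writing in November 2026, note that a matching algorithm for worst-case graphs is not known, even for integer $q$.

One obstacle is that $w_o$ lies strictly above the uniqueness threshold of the $\Delta$-regular tree. Between the two, correlation decay under worst-case boundary conditions fails, and Glauber dynamics from a worst-case start can take exponential time [6].

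### New results

A step of *Glauber dynamics* picks a uniform edge $e$ and resamples it. The edge becomes open with probability $w/(1+w)$ if its endpoints are connected in $A\setminus\{e\}$, and with probability $w/(q+w)$ otherwise.

**Theorem 1.** *Fix an integer $\Delta\ge3$ and reals $q>2$ and $0<w<w_o(q,\Delta)$. There is a constant $C$ such that the following holds for every graph $G$ of maximum degree at most $\Delta$ and every $\delta\in(0,\frac12)$. After any number $t\ge(n/\delta)^C$ of steps, Glauber dynamics started from $\emptyset$ is within total variation distance $\delta$ of $\mu_{G,w}$. Consequently $Z_G(q,w)$ has an FPRAS on these graphs.*

As usual, the algorithmic statement assumes that the constants $q,w$ are efficiently computable. Together with [12], this locates the computational threshold.

**Corollary 2.** *For all integers $q,\Delta\ge3$, the ferromagnetic Potts partition function on graphs of maximum degree $\Delta$ has an FPRAS if $\beta<\beta_o$, and is #BIS-hard to approximate if $\beta>\beta_o$.*

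The main probabilistic input says that no graph of maximum degree $\Delta$ develops a giant cluster before the random regular graph does. Throughout, put
$$r=q-1,\qquad a=\frac{r(1+w)}{r+w}\in(1,r),\qquad \varepsilon=\log r-\frac\Delta2\log a .$$
The number $a$ increases with $w$ and equals $r^{2/\Delta}$ at $w=w_o$. Hence $w<w_o$ if and only if $\varepsilon>0$.

**Theorem 3.** *Let $q>2$ and $0<w<w_o(q,\Delta)$. For every graph $G$ of maximum degree at most $\Delta$ and every $U\subseteq V$,*
$$\sum_{u,v\in U}\mu_{G,w}(u\leftrightarrow v)\le\frac{3q}{2\varepsilon^2}\,|U|.$$

We do not treat the single point $w=w_o$, and our exponent $C$ diverges as $w\uparrow w_o$. In their smaller ranges, the algorithm of [5] is deterministic and that of [18] is faster.

### Method and credits

Two of our lemmas resemble the method of Mooij and Kappen [19]. They enclose an intractable quantity in a simple set and push that set through the local operations of a recursion, so that one enclosure contains both the exact value and the Belief Propagation value. They cut cycles by cloning variables and treating what was cut away as an unknown factor.

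Similarly, Lemma 4 encloses a loop correction in a set that is preserved by its recursion and whose least element is the Belief Propagation value. Lemma 9 clones an interface and replaces everything behind it by an unknown factor in a box.

The proof has four steps.

1. We dominate the random-cluster model by an integer height function whose mass $\varepsilon$ vanishes exactly at $w_o$ (Section 3). This construction was suggested by the symmetry at $w_o$ of the two-spin approximation of Bencs, Borbényi and Csikvári [2].
2. Gaussian domination, in the spirit of Fröhlich and Park [9], gives Theorem 3 (Section 4).
3. Theorem 3 controls cluster sizes only on average. We show that it nevertheless forces logarithmic *treedepth* (Section 5), by adapting the decision-tree method of [8, 16].
4. Logarithmic treedepth gives a weak Poincaré inequality, and then convergence (Sections 6 and 7). Combining weak Poincaré inequalities with annealing is due to Huang, Mohanty, Rajaraman and Wu [15]. Canonical paths and monotonicity are used for the same purpose on random graphs in [11].

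## 2. Standard facts

We write $\mu=\mu_{G,w}$. For $\xi\subseteq S\subseteq E$, let $\mu(\cdot\mid S,\xi)$ denote $\mu$ conditioned on $A\cap S=\xi$. The following facts hold for $q\ge1$. For the first three, see [13, Chapters 2–3].

**(F1)** Given the states of any other edges, an edge is open with probability in $[b,1-b]$, where $b=\min\{\frac{w}{q+w},\frac1{1+w}\}$.

**(F2)** The measure is monotonic: $\mu(e\in A\mid S,\xi)$ is increasing in $\xi$. Increasing functions are positively correlated (the FKG inequality).

**(F3)** $\frac{d}{d\log w}\mathbb E_\mu f=\operatorname{Cov}_\mu(f,|A|)$. In particular, expectations of increasing functions increase with $w$.

**(F4)** (Two-function OSSS inequality for monotonic measures, [8] and [16, Theorem 2.2].) Let $f,g:2^E\to\{0,1\}$ with $f$ increasing. Suppose a decision tree computes $g$ and queries the edge $e$ with probability $\rho_e$. Then
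$$\operatorname{Cov}_\mu(f,g)\le\sum_e\rho_e\operatorname{Cov}_\mu(f,\mathbf 1_{e\in A}).$$

From now on $q>2$, $0<w<w_o$, and all graphs have maximum degree at most $\Delta$.

## 3. A dominating height function

For a graph $H$ and $\phi\in\mathbb Z^{V(H)}$, define
$$\Omega_H(\phi)=\prod_{uv\in E(H)}a^{-|\phi_u-\phi_v|/2}\sum_{R\subseteq E(H)}w^{|R|}(q-2)^{k(R)}\prod_{uv\in R}\mathbf 1_{\phi_u=\phi_v},$$
$$W_H(\phi)=\Omega_H(\phi)\prod_{v\in V(H)}e^{-\varepsilon_v|\phi_v|},\qquad \varepsilon_v=\log r-\tfrac12\deg_H(v)\log a\ \ge\ \varepsilon .$$
Since $\Omega_H$ is bounded, $W_H$ is summable and has finite moments.

Moving the degree terms onto the edges gives a second form of the weight:
$$W_H(\phi)=\prod_v r^{-|\phi_v|}\prod_{\substack{uv\in E(H)\\ \phi_u\phi_v>0}}a^{\min(|\phi_u|,|\phi_v|)}\sum_{R\subseteq E(H)}w^{|R|}(q-2)^{k(R)}\prod_{uv\in R}\mathbf 1_{\phi_u=\phi_v}.\tag{1}$$

Two identities follow from (1). First, if $S_+,S_0,S_-$ are the sets where $\phi$ is positive, zero and negative, then
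$$W_H(\phi)=W_{H[S_+]}(\phi|_{S_+})\;Z_{H[S_0]}(q-2,w)\;W_{H[S_-]}(-\phi|_{S_-}).\tag{2}$$
Second, if $\phi\ge0$ everywhere, then
$$W_H(\phi+1)=\gamma_HW_H(\phi),\qquad \gamma_H:=a^{|E(H)|}r^{-|V(H)|}\le e^{-\varepsilon|V(H)|}.\tag{3}$$

Call a function of graphs *multiplicative* if it factorizes over components. Write $H_A=(V(H),A)$. Let $Y(H)=\sum_{\phi\ge1}W_H(\phi)$, and define $F$ by requiring
$$Y(H)=\sum_{A\subseteq E(H)}w^{|A|}F(H_A)\quad\text{for all }H.\tag{4}$$
By Möbius inversion, $F$ exists and is unique, and it is multiplicative because $Y$ is. For a single vertex, $F(K_1)=(q-2)\sum_{j\ge1}r^{-j}=1$.

Let $\mathcal C$ be the set of multiplicative functions that equal $1$ on $K_1$ and do not decrease when an edge is added. Every member of $\mathcal C$ is at least $1$.

**Lemma 4.** $F\in\mathcal C$.

*Proof.* **A recursion for $F$.** By (3), (2) and (4),
$$Y(H)=\gamma_H\sum_{S\subseteq V(H)}Y(H[S])\,Z_{H-S}(q-2,w)=\gamma_H\sum_{A\subseteq E(H)}w^{|A|}\prod_{C}\big(F(C)+q-2\big).\tag{5}$$
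Here and below, $C$ ranges over the components of $H_A$, regarded as graphs. The last equality assigns each component either to $S$ or to its complement.

Put $p=a/r\in(0,1)$. The definition of $a$ gives $1+w(1-p)=a$. For multiplicative $f$, define
$$(\Phi f)(H)=\sum_{A\subseteq E(H)}p^{|A|}(1-p)^{|E(H)\setminus A|}\;r^{|A|-|V(H)|}\prod_C\big(f(C)+q-2\big).$$
Exchanging the order of summation gives
$$\sum_{B\subseteq E(H)}w^{|B|}(\Phi F)(H_B)=r^{-|V(H)|}\sum_A(wpr)^{|A|}\big(1+w(1-p)\big)^{|E(H)\setminus A|}\prod_C\big(F(C)+q-2\big).$$
Since $pr=1+w(1-p)=a$, the right side is $Y(H)$ by (5). Uniqueness in (4) gives $F=\Phi F$.

**The recursion preserves $\mathcal C$.** For $\theta\in[0,1]$, let $T_\theta f$ be the multiplicative function that equals $1-\theta+\theta f$ on connected graphs. We claim that $T_\theta$ preserves $\mathcal C$.

Let $f\in\mathcal C$. Adding an edge inside a component clearly does not decrease $T_\theta f$. Suppose the edge joins two components with $f$-values $x,y\ge1$. The merged component has $f$-value at least $xy$, and
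$$(1-\theta+\theta xy)-(1-\theta+\theta x)(1-\theta+\theta y)=\theta(1-\theta)(x-1)(y-1)\ge0 .$$
This proves the claim.

The map $\Phi$ is the composition of three operations:

1. apply $T_{1/r}$;
2. multiply by $r^{c}$, where the cyclomatic number $c$ is the number of edges minus the number of vertices plus the number of components;
3. average over the spanning subgraph that keeps each edge independently with probability $p$.

The second operation preserves $\mathcal C$ because $r>1$ and $c$ is additive over components, zero on $K_1$, and nondecreasing in the edge set. The third preserves $\mathcal C$ by independence and the obvious coupling. Hence $\Phi(\mathcal C)\subseteq\mathcal C$.

**Convergence.** Let $F_0\equiv1$ and $F_{j+1}=\Phi F_j$, so that every $F_j$ lies in $\mathcal C$. If $H$ is connected and has an edge, then
$$(\Phi f)(H)=\gamma_Hf(H)+Q_H(f),$$
where $Q_H(f)$ is a polynomial in the values of $f$ on connected graphs with fewer edges. We have $0<\gamma_H<1$ and $F=\Phi F$. Induction on the number of edges, starting from $F_j(K_1)=F(K_1)$, therefore gives $F_j(H)\to F(H)$. Finally, $\mathcal C$ is closed under pointwise limits. ∎

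The iteration also shows that $F=1$ on forests, so $F$ measures the effect of cycles.

Now let $\phi\in\mathbb Z^V$ be random, with law proportional to $W_G$.

**Lemma 5.** *For all $u,v\in V$, $\ \mu(u\leftrightarrow v)\le\frac q2\,\mathbb E[\phi_u\phi_v]$.*

*Proof.* Let $\sigma_v=\operatorname{sgn}\phi_v\in\{-1,0,1\}$. By (2) and (4), $\sigma$ is a marginal of the following measure on pairs $(A,\sigma)$. The function $\sigma$ is constant on each component $C$ of $G_A$. The weight of the pair is $w^{|A|}$, times $F(C)$ for each component of sign $+1$ or $-1$, times $q-2$ for each component of sign $0$.

Summing over signs gives $A$ the weight $w^{|A|}q^{k(A)}h(A)$, where $h(A)=(T_{2/q}F)(G_A)$. The function $h$ is increasing, by Lemma 4 and the claim in its proof.

Given $A$, the signs of different components are independent and symmetric. A component $C$ has nonzero sign with probability $2F(C)/(2F(C)+q-2)\ge2/q$. By the FKG inequality,
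$$\mathbb E[\sigma_u\sigma_v]\ge\frac2q\,\frac{\mathbb E_\mu[h\,\mathbf 1_{u\leftrightarrow v}]}{\mathbb E_\mu h}\ge\frac2q\,\mu(u\leftrightarrow v).$$

To pass from $\sigma$ to $\phi$, read (1) as a joint weight for $(\phi,R)$, and condition on $|\phi|$ and $R$. The weight of the nonzero signs is then a product of edge factors $\alpha+\alpha'\sigma_x\sigma_y$ with $\alpha,\alpha'\ge0$. Expanding the product shows that $\mathbb E[\sigma_u\sigma_v\mid|\phi|,R]\ge0$; this is Griffiths' first inequality. Since $|\phi_u\phi_v|\ge1$ whenever $\sigma_u\sigma_v\ne0$, we obtain $\mathbb E[\phi_u\phi_v]\ge\mathbb E[\sigma_u\sigma_v]$. ∎

## 4. Gaussian domination

**Lemma 6.** *For every $x\in\mathbb R^V$, $\ \mathbb E(x\cdot\phi)^2\le3\varepsilon^{-2}\|x\|_2^2$.*

*Proof.* The functions $a^{-|z|/2}$ and $\mathbf 1_{z=0}$ on $\mathbb Z$ are Fourier transforms of positive measures on the circle, namely a Poisson kernel and the uniform measure. The function $\Omega_G$ is a nonnegative combination of products of these functions evaluated at differences $\phi_u-\phi_v$. Hence
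$$\Omega_G(\phi)=\int e^{i\vartheta\cdot\phi}\,\nu(d\vartheta)$$
for a finite positive measure $\nu$ on $[0,2\pi)^V$.

Let $g_s$ be the centred Gaussian density of variance $s$. For $s\in(0,\infty)^V$ and $y\in\mathbb R^V$, Poisson summation gives
$$\Theta_s(y):=\sum_\phi\Omega_G(\phi)\prod_vg_{s_v}(\phi_v-y_v)=\int\prod_v\sum_{j\in\mathbb Z}e^{iy_v(\vartheta_v+2\pi j)}e^{-s_v(\vartheta_v+2\pi j)^2/2}\,\nu(d\vartheta).$$
By the triangle inequality,
$$\Theta_s(y)\le\Theta_s(0).\tag{6}$$

Next we use the standard identity
$$\int_0^\infty g_s(z)\,e^{-\lambda^2s/2}\,ds=\lambda^{-1}e^{-\lambda|z|},\qquad\lambda>0.\tag{7}$$
It shows that $\phi$ is a marginal of the pair $(\phi,s)$ with density proportional to $\Omega_G(\phi)\prod_vg_{s_v}(\phi_v)e^{-\varepsilon_v^2s_v/2}$.

Taking $y_v=ts_vx_v$ in (6) gives $\mathbb E[e^{t\,x\cdot\phi}\mid s]\le\exp(\frac{t^2}2\sum_vs_vx_v^2)$. Average over $\pm t$, let $t\to0$, and then take the expectation over $s$. This yields
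$$\mathbb E(x\cdot\phi)^2\le\sum_vx_v^2\,\mathbb Es_v.\tag{8}$$

Differentiating (7) in $\lambda$ gives $\mathbb E[s_v\mid\phi]=|\phi_v|/\varepsilon_v+1/\varepsilon_v^2$. In particular, $\mathbb Es_v$ is finite. By (8) for a coordinate vector, $\mathbb E|\phi_v|\le\sqrt{\mathbb Es_v}$. Thus $z=\varepsilon_v\sqrt{\mathbb Es_v}$ satisfies $z^2\le z+1$, so $z^2<3$. Substituting $\mathbb Es_v\le3/\varepsilon^2$ in (8) finishes the proof. ∎

**Proof of Theorem 3.** Sum Lemma 5 over $u,v\in U$, and apply Lemma 6 with $x=\mathbf 1_U$. ∎

## 5. Configurations have logarithmic treedepth

Fix $w'\in(w,w_o)$, and let $K$ be the constant of Theorem 3 at $w'$. Every nonempty $U\subseteq V$ contains a vertex $x$ with $\sum_{u\in U}\mu_{G,w'}(u\leftrightarrow x)\le K$. Starting from $U=V$, remove such vertices from $U$ one at a time, and number them $1,\dots,n$ in order of removal. Then
$$\sum_{u\ge x}\mu_{G,w'}(u\leftrightarrow x)\le K\qquad\text{for every }x.\tag{9}$$
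This order is used only in the analysis.

For a configuration $A$, let $D_u$ be the vertex set of the component of $u$ in the open graph induced on $\{1,\dots,u\}$. Call $u$ an *ancestor* of $x$ if $x\in D_u$, and let $N_x$ be the number of ancestors of $x$. Then $N_x$ is an increasing function of $A$. It is the depth of $x$ in the elimination forest of $(V,A)$ for our order.

**Lemma 7.** *For every $x$ and every $L\ge K$, $\ \mu_{G,w}(N_x\ge L)\le(w/w')^{(L-K)/(2K)}$.*

*Proof.* Work at any edge weight $\tilde w\in[w,w']$. By (9) and (F3), $\mathbb EN_y\le K$ for every vertex $y$. Let $f=\mathbf 1_{N_x\ge L}$.

For each $u$, the indicator $\mathbf 1_{x\in D_u}$ is computed by exploring $D_u$ from $u$. This decision tree queries an edge $yz$ only if $y\in D_u$ or $z\in D_u$. Summed over $u$, the query probabilities of $yz$ are therefore at most $\mathbb EN_y+\mathbb EN_z\le2K$.

Summing (F4) over $u$, and using that $\operatorname{Cov}(f,\mathbf 1_{e\in A})\ge0$, we get
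$$(L-K)\,\mathbb Ef\le\operatorname{Cov}(f,N_x)\le2K\operatorname{Cov}(f,|A|)=2K\,\frac{d\,\mathbb Ef}{d\log\tilde w}.$$
If $f\equiv0$ there is nothing to prove. Otherwise divide by $\mathbb Ef$, integrate from $w$ to $w'$, and use $\mathbb Ef\le1$ at $w'$. ∎

## 6. A weak Poincaré inequality

For $\xi\subseteq S\subseteq E$, the *interface* $I(S,\xi)$ is the set of vertices incident both to an edge of $\xi$ and to an edge of $E\setminus S$.

### 6.1 An exploration with a small interface

**Lemma 8.** *There is a decision tree that reveals all edges, in an adaptive order $e_1,\dots,e_m$, with the following property. For every $A$ and $j$, the set $S_j=\{e_1,\dots,e_j\}$ satisfies*
$$|I(S_j,A\cap S_j)|\le(\Delta+1)\max_xN_x(A).$$

*Proof.* To *process* a vertex is to reveal its unrevealed edges one at a time. A *$t$-component* is a component of the open graph induced on $\{1,\dots,t-1\}$. Ties are broken by any fixed rule.

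For $z<t$, the procedure $\mathrm{Explore}(z,t)$ sets its current vertex to $u=z$ and does the following.

1. Process $u$.
2. While $u$ has an unprocessed open neighbour $y<u$, call $\mathrm{Explore}(y,u)$.
3. If $D_u$ has an open neighbour outside $D_u$ that is smaller than $t$, set $u$ to the smallest such vertex and return to step 1. Otherwise stop.

We claim that if no vertex of the $t$-component $Q$ of $z$ has been processed, then the call processes exactly $Q$. We use induction on $t$, with the following invariant: at the start of step 1, the processed part of $Q$ is either empty or a single $u$-component adjacent to $u$.

The set $D_u\subseteq Q$ consists of $u$ and the $u$-components adjacent to $u$. By induction, each call in step 2 processes one of these components. After step 2, the processed part of $Q$ is therefore exactly $D_u$. In particular, step 3 uses only revealed edges.

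Every open neighbour of $D_u$ outside $D_u$ exceeds $u$. If $u'$ is the smallest one, then $D_u$ is a $u'$-component adjacent to $u'$, which restores the invariant. If there is none below $t$, then $D_u=Q$. This proves the claim.

The decision tree calls $\mathrm{Explore}(z,n+1)$ on an unprocessed vertex $z$ until none remains.

Suppose $e_j$ is revealed while $x$ is being processed. Let $u_1>\dots>u_\ell=x$ be the current vertices of the calls in progress. Calls made from $u_i$ stay inside $D_{u_i}$, so every $u_i$ is an ancestor of $x$. Each processed vertex is of one of three kinds:

* (a) it lies in a completely processed component of $(V,A)$;
* (b) it is one of the $u_i$;
* (c) it lies in a completely processed $u_i$-component contained in $D_{u_i}$, for some $i$.

Let $y\ne x$ be in the interface. Then $y$ is unprocessed, and it has an open neighbour $y'$ that is processed or equal to $x$. Case (a) is impossible for $y'$. If $y'$ is one of the $u_i$, then $y$ is a neighbour in $G$ of an ancestor of $x$. In case (c), $y$ lies outside the $u_i$-component of $y'$, so $y\ge u_i$. Then $x\in D_{u_i}\subseteq D_y$, so $y$ is an ancestor of $x$.

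The interface thus consists of ancestors of $x$ and their neighbours, and has size at most $(\Delta+1)N_x$. ∎

### 6.2 Cloning the interface

**Lemma 9.** *If $\xi'\subseteq\xi\subseteq S$ and $B\subseteq E\setminus S$, then*
$$\mu(\xi\cup B\mid S,\xi)\le q^{2|I(S,\xi)|}\,\mu(\xi'\cup B\mid S,\xi').$$

*Proof.* Let $I=I(S,\xi)$. In the graph $(V,\xi\cup B)$, replace each vertex of $I$ by two clones, one carrying its edges in $\xi$ and the other its edges in $B$. The two edge sets are now vertex-disjoint, so the new graph has $k(\xi)+k(B)-n+|I|$ components.

Gluing the clones back removes between $0$ and $|I|$ components. Hence, as a function of $B$,
$$\mu(\xi\cup B\mid S,\xi)\ \propto\ w^{|B|}q^{k(B)}\psi(B),\qquad1\le\psi(B)\le q^{|I|}.$$
This conditional law is therefore within a factor $q^{|I|}$, in both directions, of the random-cluster measure on $(V,E\setminus S)$. The same holds for $\xi'$, whose interface is contained in $I$. ∎

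### 6.3 The inequality

For $f:2^E\to\mathbb R$, put
$$|\nabla f|^2(A)=\sum_{e\in E}\big(f(A)-f(A\triangle\{e\})\big)^2,\qquad\mathcal D(f)=\mathbb E_\mu|\nabla f|^2,\qquad\operatorname{osc}f=\max f-\min f.$$

**Proposition 10.** *There is $C_1=C_1(q,w,\Delta)$ such that, for every $G$, every $f$ and every $\eta\in(0,\frac12)$,*
$$\operatorname{Var}_\mu f\le(n/\eta)^{C_1}\,\mathcal D(f)+\eta\,(\operatorname{osc}f)^2 .$$

*Proof.* Set
$$L=K+\frac{2K\log(mn/\eta)}{\log(w'/w)},\qquad M=(\Delta+1)L .$$
Call $A$ *good* if $\max_xN_x(A)<L$. By Lemma 7, a sample from $\mu$ fails to be good with probability at most $\eta/m$.

**A coupling.** Fix $i\in\{1,\dots,m\}$. We generate two configurations $X,X'$ from independent uniform variables $U_1,\dots,U_m$ on $[0,1]$.

At step $j$, let $e_j$ be the edge that the decision tree of Lemma 8 selects on the basis of $X\cap S_{j-1}$. Put $e_j$ in $X$ if and only if
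$$U_j<\mu(e_j\in A\mid S_{j-1},X\cap S_{j-1}).$$
Decide whether the same edge is in $X'$ by the same rule, with $X'\cap S_{j-1}$ in place of $X\cap S_{j-1}$. The one exception is that $e_i$ is never put in $X'$.

Then $X\sim\mu$, and $X'\subseteq X$ by (F2). The two configurations agree on $S_{i-1}$.

Let $\mathcal G_j=\sigma(U_1,\dots,U_j)$. The edge $e_{j+1}$ is $\mathcal G_j$-measurable. Backward induction on $j$ therefore shows that, for $j\ge i$ and conditionally on $\mathcal G_j$,
$$X\sim\mu(\cdot\mid S_j,X\cap S_j),\qquad X'\sim\mu(\cdot\mid S_j,X'\cap S_j).\tag{10}$$
By (10) with $j=i$, the law of $X'$ is that of sampling $\mu$ along the decision tree with the $i$th answer forced to be "closed". So (F1) gives
$$\mathbb P(X'=A)\le\mu(A)/b\qquad\text{for all }A.\tag{11}$$

**Reduction to the coupled pairs.** Let $\mathcal F_j$ be generated by the first $j$ answers of the decision tree on $X$. Put $p_i=\mathbb P(e_i\in X\mid\mathcal F_{i-1})$ and
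$$d_i=\mathbb E[f(X)\mid\mathcal F_{i-1},e_i\in X]-\mathbb E[f(X)\mid\mathcal F_{i-1},e_i\notin X].$$
Orthogonality of martingale increments gives $\operatorname{Var}_\mu f=\sum_i\mathbb E[p_i(1-p_i)d_i^2]$. By (10),
$$d_i=\mathbb E[f(X)-f(X')\mid\mathcal F_{i-1},e_i\in X].$$
Jensen's inequality now gives
$$\operatorname{Var}_\mu f\le\sum_{i=1}^m\mathbb E\big(f(X)-f(X')\big)^2,\tag{12}$$
where the $i$th term uses the $i$th coupling.

**A path from $X$ to $X'$.** For $i-1\le j\le m$, define
$$X^{(j)}=(X'\cap S_j)\cup(X\setminus S_j).$$
Then $X^{(i-1)}=X$ and $X^{(m)}=X'$, and consecutive terms differ in at most one edge. By Cauchy–Schwarz,
$$\big(f(X)-f(X')\big)^2\le m\sum_{j=i}^m|\nabla f|^2(X^{(j)}).\tag{13}$$

Let $I_j=I(S_j,X\cap S_j)$, which is $\mathcal G_j$-measurable. For $j\ge i$, (10) and Lemma 9 give
$$\mathbb P(X^{(j)}=A\mid\mathcal G_j)\le q^{2|I_j|}\,\mathbb P(X'=A\mid\mathcal G_j).$$
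If $X$ is good, then $|I_j|\le M$ by Lemma 8. Using (11),
$$\mathbb P(X^{(j)}=A,\ X\text{ good})\le\mathbb P(X^{(j)}=A,\ |I_j|\le M)\le q^{2M}\mu(A)/b .$$

Apply (13) when $X$ is good, and the trivial bound $(\operatorname{osc}f)^2$ otherwise. Each term of (12) is then at most
$$m^2q^{2M}b^{-1}\,\mathcal D(f)+\frac\eta m(\operatorname{osc}f)^2 .$$
Sum over $i$. Since $m\le\Delta n$ and $M=O(\log(n/\eta))$, the coefficient $m^3q^{2M}/b$ is at most $(n/\eta)^{C_1}$. ∎

## 7. Proof of Theorem 1

List the edges of $G$ in any fixed order. Let $G_i$ be the spanning subgraph with the first $i$ edges, and let $\mu_i=\mu_{G_i,w}$. Then $\mu_0$ is the point mass at $\emptyset$, and $\mu_{i-1}$ is $\mu_i$ conditioned on the $i$th edge being closed. Set
$$\eta=(b\delta/m^2)^2,\qquad\Lambda=mb^{-2}(n/\eta)^{C_1},\qquad T=\lceil\Lambda/\eta\rceil .$$

**Adding one edge.** Let $P_i$ be the chain on subsets of $E(G_i)$ that picks a uniform edge of $G$, resamples it if it belongs to $G_i$, and otherwise does nothing. It is an average of orthogonal projections in $L^2(\mu_i)$, so its spectrum lies in $[0,1]$. With all quantities taken for $G_i$, (F1) gives
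$$\operatorname{Var}f-\operatorname{Var}P_if=\langle f,(1-P_i^2)f\rangle\ge\langle f,(1-P_i)f\rangle\ge\frac{b^2}m\,\mathcal D(f).$$

Let $f$ be the density of $\mu_{i-1}$ with respect to $\mu_i$. It takes values in $[0,1/b]$, and so does $P_i^tf$, which is the density of $\mu_{i-1}P_i^t$. By Proposition 10 for $G_i$, the nonincreasing sequence $v_t=\operatorname{Var}P_i^tf$ satisfies
$$v_t\le\Lambda(v_t-v_{t+1})+\eta/b^2 .$$
Summing over $0\le t<T$ gives $v_T\le\Lambda v_0/T+\eta/b^2\le2\eta/b^2$. Hence
$$d_{TV}(\mu_{i-1}P_i^T,\mu_i)\le\tfrac12\sqrt{v_T}\le\sqrt\eta/b .$$
Markov kernels contract total variation distance, so
$$d_{TV}(\mu_0P_1^T\cdots P_m^T,\ \mu)\le m\sqrt\eta/b.\tag{14}$$

**Comparison with Glauber dynamics.** Fix $t\ge mT$. Run three chains, using at each step the same edge and the same uniform variable for the update:

* $X^+$ is Glauber dynamics on $G$ started from $\mu$;
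* $X$ is Glauber dynamics on $G$ started from $\emptyset$;
* $X^-$ stays at $\emptyset$ for $t-mT$ steps and then makes $T$ steps of each of $P_1,\dots,P_m$.

The update rule is monotone, and any edge whose update $X^-$ skips is closed in $X^-$. So $X^-\subseteq X\subseteq X^+$ at all times. By (14),
$$\mathbb P(X_t\ne X_t^+)\le\mathbb E|X_t^+|-\mathbb E|X_t^-|\le m\cdot m\sqrt\eta/b=\delta .$$
Since $X_t^+\sim\mu$ and $mT\le(n/\delta)^C$ for a suitable constant $C$, this proves the convergence statement.

**Counting.** We have $Z_G=q^n\prod_{i=1}^m\pi_i^{-1}$, where
$$\pi_i=Z_{G_{i-1}}/Z_{G_i}=\mu_i(\text{the }i\text{th edge is closed})\ge b .$$
For each $i$, draw $O(m^3/\delta^2)$ independent samples, each within total variation distance $b\delta/(8m)$ of $\mu_i$. By Chebyshev's inequality, their empirical mean estimates $\pi_i$ to relative error $\delta/(4m)$ with probability at least $1-1/(4m)$. The resulting product approximates $Z_G$ within a factor $e^{\pm\delta}$ with probability at least $3/4$. This is an FPRAS. ∎

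**Remark.** Theorem 3 also bounds critical points. Suppose the free random-cluster measure on $\mathbb Z^d$, $d\ge2$, has an infinite cluster of density $\theta>0$. Uniqueness of that cluster and the FKG inequality [13] make every connection probability at least $\theta^2$. For $w<w_o(q,2d)$ this contradicts Theorem 3, whose bound passes to the infinite-volume limit. Hence $w_c(\mathbb Z^d,q)\ge w_o(q,2d)$ for all $q>2$. For $d=2$ this reads $w_c\ge\sqrt{q-1}$, and the exact value is $\sqrt q$ [1].
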